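\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\PP}{\mathbb{P}^3}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\kk}{\mathbf{k}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Reducible moduli of instanton bundles]{Reducible moduli spaces of
mathematical instanton vector bundles on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I_n$ be the moduli space of rank-2 mathematical instanton bundles with
second Chern class $n$ on $\PP$. A theorem of Tikhomirov asserts that, for odd
$n$, the scheme $I_n$ is integral of dimension $8n-3$. We show that this
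assertion is false. For $n=N(N-2)$, $N\ge5$, we construct a family of pairwise
non-isomorphic $n$-instantons of dimension $\binom{N+1}{3}$. It follows that
$I_n$ is reducible and of dimension greater than $8n-3$ whenever $N\ge46$, for
example for $n=2115$.
\end{abstract}

\maketitle

\section{Introduction}

A rank-2 vector bundle $E$ on $\PP$ is called a {\it mathematical
$n$-instanton}, $n\ge1$, if
\begin{equation}\label{inst}
c_1(E)=0,\qquad c_2(E)=n,\qquad h^0(E)=h^1(E(-2))=0.
\end{equation}
Such bundles are stable, and their isomorphism classes form an open subscheme
$I_n$ of the Gieseker--Maruyama moduli scheme. The expected dimension of $I_n$
is $8n-3$.

For $n=1,2,3,4,5$ the irreducibility of $I_n$ was established in \cite{B1},
\cite{H}, \cite{ES}, \cite{B2} and \cite{CTT}, in this order. The main theorem
of Tikhomirov's paper \cite[Theorem 1.1]{T1} is the following statement.

\medskip
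\noindent $(*)$ {\it For every odd $n$ the scheme $I_n$ is integral of
dimension $8n-3$.}
\medskip

\noindent Irreducibility for even $n$ is asserted in \cite{T2}. Jardim and
Verbitsky \cite{JV} assert that $I_n$ is smooth of dimension $8n-3$ for all $n$,
and a short argument for irreducibility is proposed by Halic and Tajarod
\cite{HT}.

Our original aim was a simpler proof of $(*)$. We give no such proof, because
$(*)$ is false: both the irreducibility and the value of the dimension fail.

\begin{theorem}\label{main}
Let $N\ge5$ and $n=N(N-2)$.

(i) There is an injective morphism $U\to I_n$, where $U$ is a dense open subset
of an affine space of dimension $\binom{N+1}{3}$.

(ii) If $N\ge46$, then $I_n$ is reducible and $\dim I_n>8n-3$.
\end{theorem}

Since $n$ has the same parity as $N$, statement $(*)$ fails for infinitely many
odd $n$. For $N=47$ we get
\[
n=2115,\qquad \dim I_n\ge17296,\qquad 8n-3=16917.
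\]
Theorem \ref{main} also contradicts the assertions about $I_n$ quoted above from
\cite{T2}, \cite{JV} and \cite{HT}. Its proof uses only standard facts on
coherent sheaves and their moduli, and needs no machine computation. In the
Appendix we exhibit a false step in the argument of \cite{T1}. We have not tried
to locate the errors in the other three papers, and we do not determine the least
$n$ for which $I_n$ is reducible.

The construction combines two known ideas. The first is that of the generalized
null correlation bundles of Barth--Hulek \cite{BH} and Ein \cite{E}. Four forms
$F,s,t,f$ of degrees $N,N-1,N-1,N-2$ without common zeros define a monad
\[
\OO(1-N)\to\OO(-1)\oplus2\OO\oplus\OO(1)\to\OO(N-1).
\]
With $S=\{F=0\}$, its cohomology bundle is the kernel of a map from an extension
of $\OO_S(1)$ by $2\OO$ onto $\OO_S(N-1)$. This bundle has $c_2=N(N-2)$, while
the number of coefficients of $f$ is cubic in $N$. It is not an instanton, since
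$\OO_S(N-3)$ has sections. The second idea is to replace $\OO_S$ by a nontrivial
``square root'' $\eta$ of $\OO_S$, that is, by a quadratic sheaf of the kind
attached to even sets of nodes by Catanese and Casnati \cite{C}, \cite{CC}. We
take for $S$ a union of $N$ planes, and obtain $\eta$ by gluing their structure
sheaves with the sign $-1$. Then $\eta(-1)$ and $\eta(N-3)$ have no cohomology,
which gives the instanton condition. In return, $s$ and $t$ become sections of
$\eta(N-1)$ and have to satisfy a condition on $s\wedge t$, analogous to Barth's
equation $[A,B]+a\wedge b=0$ in \cite{B2}. We solve this condition explicitly.
It does not involve $f$, which remains free.

The paper is arranged as follows. Section \ref{general} recalls two standard
facts. In section \ref{eta} we define $\eta$ and compute its cohomology. In
section \ref{sections} we construct the sections $s,t$ and the extension $\KK$
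which they define. Theorem \ref{main} is proved in section \ref{proof}. The
Appendix (section \ref{appendix}) is not used in the proof.

\section{Notation and conventions}\label{notation}

We work over an algebraically closed field $\kk$ of characteristic 0. Points are
closed points. We write $\OO=\OO_{\PP}$ and $2\OO=\OO\oplus\OO$, and denote by
$R=\bigoplus R_d$ the homogeneous coordinate ring of $\PP$. Sheaves on
subschemes of $\PP$ are regarded as $\OO$-modules, and all $\Ext$ groups are
taken on $\PP$. A sheaf is {\it acyclic} if all its cohomology groups, including
$H^0$, vanish.

For coherent sheaves $\mathcal F,\mathcal G$ we consider the graded $R$-modules
\[
\Ext^i_*(\mathcal F,\mathcal G)=\bigoplus_d\Ext^i(\mathcal F,\mathcal G(d)),
\qquad \Hom_*=\Ext^0_*.
\]
Multiplication by a form commutes with every morphism of sheaves. Hence the
connecting homomorphisms between these modules are $R$-linear, and the
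composition
\begin{equation}\label{yoneda}
\Hom_*(\mathcal G,\mathcal H)\times\Ext^1_*(\mathcal F,\mathcal G)\to
\Ext^1_*(\mathcal F,\mathcal H)
\end{equation}
is $R$-bilinear.

\section{Two general facts}\label{general}

\subsection{A component of the expected dimension}
The following is well known, see \cite[Examples 3.1.1 and 4.3.1]{H}. We recall
the proof.

\begin{lemma}\label{thooft}
For every $n\ge1$ the scheme $I_n$ has an irreducible component of dimension
$8n-3$.
\end{lemma}

\begin{proof}
Let $Y$ be a union of $n+1$ disjoint lines. The Serre construction gives a
bundle $E$, a 't~Hooft bundle, with $c_1=0$, $c_2=n$ and
\begin{equation}\label{serre}
0\to\OO(-1)\to E\to\mathcal I_Y(1)\to0,\qquad
E(1)|_Y\simeq N_{Y/\PP}\simeq2\OO_Y(1).
\end{equation}
This sequence shows that $E$ satisfies (\ref{inst}) and that $H^2(E(\pm1))=0$.
As $H^1(E(1)|_Y)=0$, we get $H^2(E\otimes\mathcal I_Y(1))=0$. Tensoring
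(\ref{serre}) with $E\simeq E^\vee$ now gives $\Ext^2(E,E)=0$. So $I_n$ is
smooth at $[E]$ of dimension $\dim\Ext^1(E,E)$, which equals $8n-3$ by stability
and Riemann--Roch.
\end{proof}

\subsection{Kernels in families}
We call a morphism of coherent sheaves $\gamma:\mathcal F\to\mathcal G$ on $\PP$
{\it good at a point} $p$ if the map of stalks $\gamma_p$ is surjective and its
kernel is a free $\OO_p$-module.

\begin{lemma}\label{open}
Regard $T=\Hom(\mathcal F,\mathcal G)$ as an affine space. The pairs
$(p,\gamma)$ such that $\gamma$ is good at $p$ form an open subset of
$\PP\times T$. On this subset the kernel of the universal morphism is locally
free, and its restriction to the fibre over $\gamma\in T$ is $\ker\gamma$.
\end{lemma}

\begin{proof}
By Nakayama's lemma, $\gamma_p$ is surjective if and only if the universal
morphism is surjective near $(p,\gamma)$. Its source and target are flat over
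$T$. So, where it is surjective, its kernel $\mathbf E$ is flat over $T$ and
restricts to $\ker\gamma$ on the fibre over $\gamma$. If $\ker\gamma_p$ is free,
lift a basis to a map $\OO_{\PP\times T}^{\oplus r}\to\mathbf E$ defined near
$(p,\gamma)$. This map is surjective near $(p,\gamma)$ by Nakayama's lemma. By
flatness its kernel restricts to zero on the fibre near $p$, hence vanishes near
$(p,\gamma)$. Thus $\mathbf E$ is free in a neighbourhood of $(p,\gamma)$, and
all pairs in this neighbourhood are good.
\end{proof}

\section{A union of planes. Sheaf $\eta$}\label{eta}

\subsection{The surface $S$}
Fix $N\ge5$ and linear forms $x_1,\dots,x_N\in R_1$, any four of which are
linearly independent. Set
\[
F=x_1\cdots x_N,\qquad S=\{F=0\},\qquad P_i=\{x_i=0\},\qquad
L_{ij}=P_i\cap P_j\quad(i\ne j).
\]
No point lies on four of the planes $P_i$. A point lying on three of them is
called a {\it triple point}.

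\begin{lemma}\label{forms}
A form of degree $d\le N-3$ on $P_i$ which vanishes at all triple points of
$P_i$ is zero.
\end{lemma}

\begin{proof}
Each line $L_{ij}$ contains $N-2>d$ triple points. So the form vanishes on the
$N-1>d$ distinct lines $L_{ij}$, $j\ne i$.
\end{proof}

We will use the usual description of $\OO_S$: local functions $g_i$ on the
planes $P_i$ with $g_i=g_j$ on $L_{ij}$ come from a unique function on $S$. To
see this near $P_1\cap P_2\cap P_3$, subtract a lift of $g_1$ to make $g_1=0$.
Then $x_1$ divides $g_2$, and subtracting a multiple of $x_1$ makes $g_2=0$ as
well. Then $x_1x_2$ divides $g_3$, and subtracting a multiple of $x_1x_2$ makes
$g_3=0$. At points on fewer planes the argument stops earlier.

\subsection{Definition and cohomology of $\eta$}
Change the sign in this description, and let $\eta$ be the kernel of
\begin{equation}\label{delta}
\delta:\ \bigoplus_i\OO_{P_i}\to\bigoplus_{i<j}\OO_{L_{ij}},\qquad
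(a^{(i)})_i\mapsto\big((a^{(i)}+a^{(j)})|_{L_{ij}}\big)_{i<j}.
\end{equation}
We always write $a^{(i)}$ for the component on $P_i$ of a section $a$ of
$\eta(d)$. If $a,b$ are local sections of $\eta$, then
$a^{(i)}b^{(i)}=a^{(j)}b^{(j)}$ on $L_{ij}$. So componentwise multiplication
defines a pairing
\begin{equation}\label{pairing}
\eta\otimes\eta\to\OO_S,\qquad a\otimes b\mapsto ab.
\end{equation}

\begin{lemma}\label{local}
(i) Let $p\in P_i$ be a point which is not triple. Near $p$ the sheaf $\eta$ is
an invertible $\OO_S$-module and (\ref{pairing}) is an isomorphism. A local
section $a$ generates $\eta$ at $p$ if and only if $a^{(i)}(p)\ne0$.

(ii) At a triple point all components of any local section of $\eta$ vanish.

(iii) The morphism $\delta$ is surjective.
\end{lemma}

\begin{proof}
(i) This is clear if $p$ lies on only one plane. If $p\in L_{ij}$, then near $p$
the section $(1,-1)$ of $\OO_{P_i}\oplus\OO_{P_j}$ is a basis of $\eta$ over
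$\OO_S$, and its square is $1$.

(ii), (iii) On the fibres at a triple point, $\delta$ induces the map
\[
\kk^3\to\kk^3,\qquad(a_1,a_2,a_3)\mapsto(a_1+a_2,\ a_1+a_3,\ a_2+a_3),
\]
which is bijective because $2\ne0$ in $\kk$. This gives (ii). At the other
points of the lines $L_{ij}$ it induces the sum map $\kk^2\to\kk$. So (iii)
follows from Nakayama's lemma.
\end{proof}

\begin{proposition}\label{acyclic}
One has $H^0(\eta(d))=0$ for $d\le N-3$. The sheaves $\eta(-1)$ and $\eta(N-3)$
are acyclic.
\end{proposition}

\begin{proof}
The first statement follows from Lemmas \ref{local}(ii) and \ref{forms}. By
Lemma \ref{local}(iii) there are exact sequences
\[
0\to\eta(d)\to\bigoplus_i\OO_{P_i}(d)\to\bigoplus_{i<j}\OO_{L_{ij}}(d)\to0.
\]
For $d=-1$ the middle and right terms are acyclic, hence so is $\eta(-1)$. For
$d=N-3$ these two terms have no higher cohomology, and their spaces of sections
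have the same dimension:
\[
N\binom{N-1}{2}=\binom N2(N-2).
\]
The map between these spaces is injective by the first statement. It is
therefore bijective, and $\eta(N-3)$ is acyclic.
\end{proof}

\section{Two sections of $\eta(N-1)$. Sheaf $\KK$}\label{sections}

\subsection{The sections $s$ and $t$}
Consider the graded $R$-module
\[
M=\bigoplus_dH^0(\eta(d))=\Hom_*(\OO,\eta).
\]
Define $z_i\in M_{N-1}$ and, for $i\ne j$, $w_{ij}\in M_{N-2}$ by
\[
z_i^{(i)}=\frac F{x_i},\qquad w_{ij}^{(i)}=\frac F{x_ix_j},\qquad
w_{ij}^{(j)}=-\frac F{x_ix_j},
\]
all other components being zero. These tuples are killed by $\delta$, because
$F/x_i$ vanishes on all the lines $L_{hk}$, and $F/(x_ix_j)$ vanishes on all of
them except $L_{ij}$. Put $w_{ii}=0$. Comparing components gives
\begin{equation}\label{relations}
w_{ji}=-w_{ij},\qquad x_jw_{ij}=z_i\quad(i\ne j),\qquad x_iz_i=0.
\end{equation}

Choose distinct scalars $\lambda_1,\dots,\lambda_N$, and linear forms $l,l'$
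defining a line which meets none of the lines $L_{ij}$. Set
\[
z=\sum_kz_k,\qquad z'=\sum_k\lambda_kz_k,\qquad w=\sum_{i,j}\lambda_jw_{ij},
\]
and define $s,t\in H^0(\eta(N-1))$ by
\begin{equation}\label{st}
s=z+l\,w,\qquad t=z'+l'w.
\end{equation}

\begin{lemma}\label{wedge}
One has $s\wedge t=0$ in $\bigwedge^2_RM$.
\end{lemma}

\begin{proof}
We use only (\ref{relations}). For $i\ne j$,
\[
z_i\wedge z_j=x_jw_{ij}\wedge z_j=w_{ij}\wedge x_jz_j=0,
\]
so $z\wedge z'=0$. Next, set $\tau_{ijk}=w_{ij}\wedge z_k$. This is alternating
in $i,j$. For $i\ne j$ we have $\tau_{iji}=w_{ij}\wedge x_jw_{ij}=0$, so
$\tau_{ijk}=0$ whenever two indices coincide. For distinct $i,j,k$,
\[
\tau_{ijk}=w_{ij}\wedge x_jw_{kj}=z_i\wedge w_{kj}=-\tau_{kji}.
\]
Thus $\tau_{ijk}$ is alternating in all three indices. Interchanging $i,k$ in
the first sum below and $j,k$ in the second, we find
\[
w\wedge z=\sum_{i,j,k}\lambda_j\tau_{ijk}=0,\qquad
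w\wedge z'=\sum_{i,j,k}\lambda_j\lambda_k\tau_{ijk}=0.
\]
Hence $s\wedge t=z\wedge z'+l'\,z\wedge w+l\,w\wedge z'=0$.
\end{proof}

\begin{lemma}\label{finite}
The set $Z=\bigcup_i\{p\in P_i\mid s^{(i)}(p)=t^{(i)}(p)=0\}$ is finite and
contains the triple points. At each point of $S\smallsetminus Z$, one of the
sections $s,t$ generates $\eta(N-1)$.
\end{lemma}

\begin{proof}
In view of Lemma \ref{local}, only the finiteness needs proof. On $P_i$ we have
\[
w^{(i)}=\sum_{j\ne i}(\lambda_j-\lambda_i)\frac F{x_ix_j},\qquad
s^{(i)}=\frac F{x_i}+l\,w^{(i)},\qquad
t^{(i)}-\lambda_is^{(i)}=(l'-\lambda_il)\,w^{(i)}.
\]
Suppose that $s^{(i)}$ and $t^{(i)}$ vanish on an irreducible curve
$C\subset P_i$. Then $w^{(i)}$ or $l'-\lambda_il$ vanishes on $C$.

In the first case $F/x_i$ vanishes on $C$, so $C=L_{ij}$ for some $j$. But on
$L_{ij}$ the form $w^{(i)}$ equals $(\lambda_j-\lambda_i)F/(x_ix_j)$, which is
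not zero.

Consider the second case. The line $\{l=l'=0\}$ misses the lines $L_{ij}$, so it
meets $P_i$ in a single point $q$, and $q$ lies on no other plane $P_j$. In
particular the plane $\{l'=\lambda_il\}$ is different from $P_i$. So $C$ is the
intersection of these two planes, and $q\in C$. But
$s^{(i)}(q)=(F/x_i)(q)\ne0$. Both cases are thus impossible.
\end{proof}

\subsection{The extension $\KK$ and the morphism $\beta$}
Using the pairing (\ref{pairing}), define the sheaf
\[
\KK=\{(v_1,v_2,a)\in2\OO(N)\oplus\eta(1)\ \mid\ v_1|_S=ta,\ \ v_2|_S=-sa\}.
\]
It fits in the exact sequence
\begin{equation}\label{K}
0\to2\OO\overset{\iota}\longrightarrow\KK\overset{\pi}\longrightarrow\eta(1)\to0,
\end{equation}
where $\iota(g_1,g_2)=(Fg_1,Fg_2,0)$ and $\pi(v_1,v_2,a)=a$.

\begin{proposition}\label{beta}
(i) The sheaf $\KK$ is locally free of rank $2$ outside $Z$.

(ii) There is a morphism $\beta:\KK\to\eta(N-1)$ such that
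$\beta\iota(g_1,g_2)=g_1s+g_2t$.
\end{proposition}

\begin{proof}
(i) Outside $S$ the map $\iota$ is an isomorphism. Let
$p\in S\smallsetminus Z$, and trivialize $\OO(1)$ near $p$. By Lemma
\ref{finite} and symmetry we may assume that $t$ generates $\eta_p$, so that
$s=gt$ with $g\in\OO_p$. By Lemma \ref{local}(i), $a\mapsto ta$ is an
isomorphism $\eta_p\to\OO_{S,p}$. Hence
\[
\KK_p\simeq\{(v_1,v_2)\in2\OO_p\mid v_2+gv_1\in F\OO_p\},
\]
and this module is free with basis $(1,-g)$, $(0,F)$.

(ii) For $b\in M_d$, let $e(b)\in\Ext^1(\eta,\OO(d-N))$ be the class of the
pull-back of
\[
0\to\OO(d-N)\overset{F}\longrightarrow\OO(d)\to\OO_S(d)\to0
\]
along the morphism $\eta\to\OO_S(d)$, $a\mapsto ba$. The resulting map $e$ is
the composition
\[
M\to\Hom_*(\eta,\OO_S)\to\Ext^1_*(\eta,\OO)
\]
of the map given by (\ref{pairing}) with a connecting homomorphism, so it is
$R$-linear. Since $M=\Hom_*(\OO,\eta)$ and the composition (\ref{yoneda}) is
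$R$-bilinear, the map
\[
M\times M\to\Ext^1_*(\eta,\eta),\qquad(b,b')\mapsto b\circ e(b')-b'\circ e(b),
\]
is $R$-bilinear and alternating. It therefore factors through
$\bigwedge^2_RM$, and Lemma \ref{wedge} gives
\begin{equation}\label{obstruction}
s\circ e(t)-t\circ e(s)=0.
\end{equation}
By the definition of $\KK$, the class of (\ref{K}) is $(e(t),-e(s))$. So in the
exact sequence
\[
\Hom(\KK,\eta(N-1))\to\Hom(2\OO,\eta(N-1))\to\Ext^1(\eta(1),\eta(N-1))
\]
the morphism $(s,t)$ is sent, up to sign, to the left side of
(\ref{obstruction}). Hence $(s,t)$ extends to $\KK$.
\end{proof}

\section{Bundles $E_f$. Proof of the main theorem}\label{proof}

\subsection{Construction of the instantons}
Fix $\beta$ as in Proposition \ref{beta}. For $f\in R_{N-2}$ set
\[
\beta_f=\beta+f\pi:\ \KK\to\eta(N-1),\qquad E_f=\ker\beta_f.
\]
Note that $\beta_f\iota=(s,t)$ for every $f$. Let $U\subset R_{N-2}$ be the set
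of those $f$ for which $\beta_f$ is good at every point of $\PP$. For $f\in U$
the sheaf $E_f$ is a rank-2 vector bundle, and we have an exact sequence
\begin{equation}\label{E}
0\to E_f\to\KK\overset{\beta_f}\longrightarrow\eta(N-1)\to0.
\end{equation}

\begin{proposition}\label{U}
The set $U$ is open in $R_{N-2}$ and nonempty.
\end{proposition}

\begin{proof}
First, every $\beta_f$ is good at every point $p\notin Z$. This is clear for
$p\notin S$. For $p\in S\smallsetminus Z$ the map $\beta_f$ is surjective at $p$
by Lemma \ref{finite}. Its source $\KK_p$ is free, and its target is isomorphic
to $\OO_p/(F)$, which has projective dimension 1. So its kernel is free.

Thus $f\in U$ if and only if $\beta_f$ is good at the finitely many points of
$Z$. By Lemma \ref{open} this is an open condition.

Choose $f\in R_{N-2}$ vanishing at no point of $Z$. At each $p\in Z$ the
morphism $f\pi$ is surjective with kernel $2\OO_p$ by (\ref{K}), so it is good at
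$p$. By Lemma \ref{open}, $\varepsilon\beta+f\pi$ is then good at all points of
$Z$ for all but finitely many $\varepsilon\in\kk$. Take such an
$\varepsilon\ne0$. Since
$\varepsilon\beta+f\pi=\varepsilon\beta_{f/\varepsilon}$, we get
$f/\varepsilon\in U$.
\end{proof}

\begin{proposition}\label{instanton}
For $f\in U$ the bundle $E_f$ is an $n$-instanton with $n=N(N-2)$.
\end{proposition}

\begin{proof}
Let $h$ be the class of a plane. As $\eta$ has rank one on each $P_i$, we have
$\ch(\eta)=Nh+\cdots$. By (\ref{K}) and (\ref{E}),
\[
\ch(E_f)=2+\ch(\eta)\big(\exp(h)-\exp((N-1)h)\big)=2-N(N-2)h^2+\cdots.
\]
So $c_1(E_f)=0$ and $c_2(E_f)=N(N-2)$.

The sheaf $\OO(-2)$ is acyclic, and so are $\eta(-1)$ and $\eta(N-3)$ by
Proposition \ref{acyclic}. Hence $\KK(-2)$ is acyclic by (\ref{K}), and
$E_f(-2)$ is acyclic by (\ref{E}).

Finally, $H^0(\eta(1))=0$ by Proposition \ref{acyclic}, so
$H^0(\KK)=H^0(2\OO)=\kk^2$. The map $\beta_f$ sends the standard basis of this
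space to $s,t$. These sections are linearly independent, since otherwise $Z$
would contain a curve. Thus $H^0(E_f)=0$.
\end{proof}

\subsection{Recovering $f$ from $E_f$}

\begin{proposition}\label{injective}
If $f,g\in U$ and $E_f\simeq E_g$, then $f=g$.
\end{proposition}

\begin{proof}
Put $E=E_f$ and $\sigma=\pi|_E:E\to\eta(1)$. Outside $Z$ the map $\beta_f\iota$
is surjective, so there $\KK=E+\iota(2\OO)$. Hence $\sigma$ is surjective
outside $Z$.

We claim that any morphism $\psi:E\to\eta(1)$ is a scalar multiple of $\sigma$.
The components $\sigma^{(i)}$ and $\psi^{(i)}$ are sections of the rank-2 bundle
$E^\vee(1)|_{P_i}$, and they vanish at the triple points by Lemma
\ref{local}(ii). So $\sigma^{(i)}\wedge\psi^{(i)}\in H^0(\OO_{P_i}(2))$ is zero
by Lemma \ref{forms}, as $2\le N-3$. By Lemma \ref{local}(i) the section
$\sigma^{(i)}$ has no zeros outside $Z$. Therefore
$\psi^{(i)}=\mu_i\sigma^{(i)}$ for a regular function $\mu_i$ on
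$P_i\smallsetminus Z$, and $\mu_i$ is constant because $Z$ is finite. On
$L_{ij}$ we have
\[
0=\psi^{(i)}+\psi^{(j)}=(\mu_i-\mu_j)\,\sigma^{(i)},
\]
so all the $\mu_i$ are equal. This proves the claim.

Since $E^\vee\simeq E$ has no sections, $\Hom(E,2\OO)=0$. By (\ref{K}) and the
claim, $\Hom(E,\KK)$ is spanned by the inclusion. In particular, the composition
$E_f\simeq E_g\subset\KK$ is a nonzero multiple of the inclusion, and $E_f=E_g$
as subsheaves of $\KK$. Then
\[
(f-g)\sigma=(\beta_f-\beta_g)|_E=0.
\]
So $f-g$ vanishes on $S\smallsetminus Z$, hence is divisible by $F$. As its
degree is $N-2<N$, it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
(i) By Proposition \ref{U}, the set $U$ is dense and open in the space
$R_{N-2}$, which has dimension $\binom{N+1}3$. By Lemma \ref{open} the bundles
$E_f$, $f\in U$, are the fibres of a vector bundle on $\PP\times U$. By
Proposition \ref{instanton} this family defines a morphism $U\to I_n$,
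$f\mapsto[E_f]$. It is injective by Proposition \ref{injective}.

(ii) By (i), $I_n$ has an irreducible component of dimension at least
$\binom{N+1}3$. For $N\ge46$,
\[
\binom{N+1}3-8n=\frac N6\big((N-2)(N-46)+3\big)>0.
\]
So this component has dimension greater than $8n-3$, and it is different from
the component given by Lemma \ref{thooft}. \qed

\begin{remark}
Rao \cite[Theorem 2.4]{R} proved that in characteristic 2 all mathematical
instantons are unobstructed, so that $I_n$ has dimension $8n-3$ there. This is
consistent with the construction above. In characteristic 2 the sign in
(\ref{delta}) disappears, $\eta$ becomes $\OO_S$, and Proposition \ref{acyclic}
fails.
\end{remark}

\section{Appendix: inverses of nets of quadrics}\label{appendix}

We point out one false step in \cite{T1}, using the notation and numbering of the
arXiv text. Let $\dim H_m=m$ and $\dim V=4$. Subsection 7.1 of that paper states
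that $A\mapsto A^{-1}$ maps the invertible elements of
\[
\mathbf S_m=S^2H_m^\vee\otimes\wedge^2V^\vee\subset
\Hom(H_m\otimes V,H_m^\vee\otimes V^\vee)
\]
isomorphically onto the invertible elements of
$\mathbf S_m^\vee=S^2H_m\otimes\wedge^2V$. In subsection 7.2 this is used to
embed the space $X_m$ of instanton data in a scheme $\widetilde X_m$. The
dimension estimate and the irreducibility are both deduced from that embedding.

The statement is false for every $m\ge2$. In coordinates, both $\mathbf S_m$ and
$\mathbf S_m^\vee$ consist of block matrices $(A_{ij})_{1\le i,j\le m}$ whose
blocks $A_{ij}=A_{ji}$ are skew-symmetric $4\times4$ matrices. Let
$\epsilon_{ij}$ be the $4\times4$ matrix units, and put
\[
a=\epsilon_{12}-\epsilon_{21}+\epsilon_{34}-\epsilon_{43},\qquad
b=\epsilon_{13}-\epsilon_{31},\qquad
c=\epsilon_{12}-\epsilon_{21}-\epsilon_{34}+\epsilon_{43}.
\]
Then $a^2=c^2=-1$ and $bab=bcb=0$, whence
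\[
\begin{pmatrix}a&b\\ b&c\end{pmatrix}^{-1}=
-\begin{pmatrix}a&abc\\ cba&c\end{pmatrix}.
\]
The matrix being inverted lies in $\mathbf S_2$. Its inverse does not lie in
$\mathbf S_2^\vee$, because $abc=\epsilon_{24}+\epsilon_{42}$ is not
skew-symmetric. For $m>2$, add $m-2$ diagonal blocks equal to $a$.

\end{document}
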